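\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\K{\mathbb{K}}
\def\P{\mathbb{P}}
\def\M{\mathcal{M}}
\def\E{\mathcal{E}}
\def\L{\mathcal{L}}
\def\O{\mathcal{O}}
\def\W{\mathcal{W}}
\def\B{\mathfrak{B}}
\def\pt{[\mathrm{pt}]}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ov}{\overline}

\begin{document}

\title[Quantum cohomology of spherical polygon spaces]{Quantum cohomology of spherical polygon spaces and of moduli spaces of flat connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
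We determine the small quantum cohomology ring, with all its parameters, of the moduli space of flat $SU(2)$-connections with traceless holonomy around an odd number $m\ge 3$ of punctures on a surface of any genus. In genus zero this is the space of polygons in $S^3$ with $m$ sides of length $\pi/2$. The relations are explicit residues on the Seiberg--Witten curve $y^2=u+z+z^{-1}$, and they satisfy a recursion. In genus zero we deduce that the spectrum of the ring consists of the polygons which close up in the group law of this curve. We also prove that the ring is isomorphic to the singular instanton homology computed by Kronheimer and Mrowka, as they expected.
\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a compact Riemann surface of genus $g$ with marked points $p_1,\dots,p_m$, where $m=2n+1$ is odd. Let $\M=\M_{g,m}$ be the moduli space of flat $SU(2)$-connections on the punctured surface whose holonomy around each $p_i$ has trace zero. It is a smooth Fano variety of dimension $3g-3+m$. For $g=0$ it parametrizes closed geodesic polygons in $S^3$ with $m$ sides of length $\pi/2$.

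Each puncture determines a circle bundle on $\M$, with Chern class $c_i$. Weitsman \cite{W} found a recursion for the intersection numbers of these classes. Agapito and Godinho \cite{AG} found one for polygons in $\mathbb{R}^3$, which correspond to small holonomies. Both works point to an analogy with the theorem of Witten and Kontsevich, where intersection numbers are governed by an integrable system.

Here we compute the quantum deformation of the intersection ring of $\M$ and show that an integrable system does govern it. The relations are residues on the spectral curve of the periodic Toda chain of $SU(2)$.

For closed surfaces the quantum ring was found by Mu\~noz \cite{Mu1}, who identified it with instanton Floer homology \cite{Mu2}. In the presence of punctures the instanton side was computed by Street \cite{St} in genus zero, by Xie and Zhang \cite{XZ} in higher genus, and by Kronheimer and Mrowka \cite{KM} in genus zero with local coefficients. The last authors state the expectation that their calculation is equivalent to that of the quantum cohomology of $\M_{0,m}$. To our knowledge the quantum ring of $\M_{g,m}$ was known only in low-dimensional cases.

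We now describe our results. Throughout, $m\ge3$ and $(g,m)\ne(0,3)$; the excluded space is a point. The ring $H^*(\M;\Q)$ is generated by
$$
\alpha=c_1(\M)/4,\qquad \delta_i=c_i/2,\qquad \psi_1,\dots,\psi_{2g}\in H^3(\M;\Q)
$$
(cf.\ Section~\ref{se:2}). We put $\gamma=-\frac12\sum_{j=1}^g\psi_j\psi_{j+g}$. We write $\bigwedge$ for the exterior algebra on the $\psi_j$, and $\bigwedge_0^l$ for the primitive part of $\bigwedge^l$. The quantum product is defined over $\Lambda=\Q[\tau_1^{\pm1},\dots,\tau_m^{\pm1}]$. Set $q_i=\tau_i^2$ and
\begin{equation}\label{eq:S}
S=\Lambda[\alpha,u,\delta_1,\dots,\delta_m]\big/\big(\delta_i^2-u-q_i-q_i^{-1},\ \ i=1,\dots,m\big).
\end{equation}

Let $z=y^2-u+\cdots$ be the Laurent series in $y^{-1}$ that solves $y^2=u+z+z^{-1}$, and let $\omega=dy/(z-z^{-1})$. For $\eta\in\{\pm1\}^m$ and an integer $k\equiv\sum\eta_i \pmod 4$, let $X(\eta,k)=y^{(m+k)/2}(1+O(y^{-1}))$ be the formal solution, with coefficients in $S[\gamma]$, of
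\begin{equation}\label{eq:ode}
\frac{dX}{X}=\Big(\frac k2\,y-\alpha-\frac{\gamma}{y^2}+\frac12\sum_{i=1}^m(y-\eta_i\delta_i)\,\frac{z+q_i^{\eta_i}}{z-q_i^{\eta_i}}\Big)\,\omega .
\end{equation}
Denote by $\langle F\rangle$ the coefficient of $y^{-1}dy$ in $F\omega$. We call $\eta$ \emph{admissible} if $\sum\eta_i\equiv1\pmod4$. For such $\eta$ we define
\begin{equation}\label{eq:W}
W^p_\eta=\big\langle y^pX(\eta,1)\big\rangle-(-1)^{g+p}\,\tau^\eta\,\big\langle y^pX(-\eta,-1)\big\rangle,\qquad \tau^\eta=\prod_i\tau_i^{\eta_i}.
\end{equation}
These polynomials obey a recursion in $p$ (cf.\ Section~\ref{se:5}). Our main theorem, proved in Section~\ref{se:6}, is the following.

\begin{Theorem}\label{thm:main}
The small quantum cohomology ring $QH^*(\M_{g,m})$ is the quotient of $S\otimes\bigwedge$ by the ideal generated by the elements
$$
\chi\cdot W^p_\eta,\qquad \chi\in{\textstyle\bigwedge_0^l},\quad 0\le l\le g,\quad p\ge g-l,\quad \eta\ \text{admissible}.
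$$
\end{Theorem}

The relations reduce any quantum monomial in the generators to monomials of degree at most $\dim\M$, on which the quantum and classical integrals agree. So the theorem determines all quantum intersection numbers of the generators.

After two examples (Section~\ref{se:7}) we turn to genus zero. Let $E_u$ be the curve $y^2=u+z+z^{-1}$, completed by a point $O$ over $z=\infty$ and a point $T$ over $z=0$. Its smooth points form a group with origin $O$. In Section~\ref{se:8} we prove that the quantum ring is described by a closing condition in this group.

\begin{Theorem}\label{thm:spec}
Let $g=0$, and specialize the $\tau_i$ to nonzero complex numbers such that the $q_i$ are distinct and different from $\pm1$. Then the points of $\operatorname{Spec}QH^*(\M_{0,m})$ correspond bijectively to the tuples $(u,P_1,\dots,P_m)$ with
$$
u\in\C,\qquad P_i\in E_u,\qquad z(P_i)=q_i,\qquad P_1+\cdots+P_m=O,
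$$
taken up to a simultaneous change of sign of the $P_i$. For generic $\tau$ the ring is semisimple.
\end{Theorem}

Finally, let $Z_m$ be the orbifold $S^1\times S^2$ with cone angle $\pi$ along $m$ parallel circles. Let $I(Z_m;\Gamma)=I^+\oplus I^-$ be its singular instanton homology with local coefficients in $\Q[\tau^{\pm1}]$, decomposed under the involution $\epsilon$ of \cite{KM}. In Section~\ref{se:9} we prove the following case of the Atiyah--Floer correspondence, including the products.

\begin{Theorem}\label{thm:AF}
For odd $m\ge5$, the specializations of $QH^*(\M_{0,m})$ at $\tau_1=\cdots=\tau_m=\tau$ and at $\tau_1=\cdots=\tau_m=-\tau$ are isomorphic to the two summands of $I(Z_m;\Gamma)$. Up to orientation conventions, quantum multiplication by $\alpha$ and $\delta_i$ corresponds to the operators with the same names.
\end{Theorem}

The only Gromov--Witten invariants that we compute count curves of anticanonical degree one and two. A rigidity argument then forces all higher corrections. The idea of recovering deformed relations from their subleading terms and syzygies comes from \cite{KM}, and the induction on primitive components comes from \cite{Mu1,Mu2}. Section~\ref{se:3} adapts work of Kirwan \cite{Ki} and Zagier \cite{Z} (see also \cite{EK,XZ}). The analysis of rational curves follows that of Sun \cite{Su} for ordinary bundles.

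The appearance of $E_u$ is suggested by physics \cite{SW,LM} and by Teleman's program \cite{Te}. The quadrics in \eqref{eq:S} are the periodic Toda relations of Guest and Otofuji \cite{GO}, and the addition law is implicit in the mirror potentials and kernels of \cite{BGM,KO}. None of these predictions is used in the proofs. We do not treat $m=1$, even $m$, or other conjugacy classes.

\section{Setting and background on parabolic bundles}\label{se:2}

By \cite{MS}, $\M$ is the moduli space of stable parabolic bundles $(E,\ell_1,\dots,\ell_m)$. Here $E$ has rank two and trivial determinant, and $\ell_i\subset E_{p_i}$ is a line. A line subbundle $L\subset E$ has \emph{type} $(\eta,k)$, where $\eta_i=1$ if $L_{p_i}=\ell_i$, $\eta_i=-1$ otherwise, and
$$
k=4\deg L+\textstyle\sum\eta_i .
$$
The integer $k$ is odd, and $E$ is stable when $k<0$ for every $L$. The space $\M$ carries a universal bundle, and $c_1(\M)$ is a K\"ahler class \cite{MW}.

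A \emph{map of type} $(\eta,k)$ is a nonzero map $L\to E$, with $4\deg L=k-\sum\eta_i$, that sends $L_{p_i}$ into $\ell_i$ whenever $\eta_i=1$. Unless it is the inclusion of a subbundle of type $(\eta,k)$, its saturation has a type $(\eta',k')$ with $k'>k$. We write $\sigma_i\eta$ for $\eta$ with its $i$-th sign changed, and we put $B_\eta=\frac12\sum\eta_i\delta_i$.

Let $\B$ be the stack of all such parabolic bundles, stable or not, with universal bundle $\E$. Put $\delta_i=c_1(\E_{p_i}/\ell_i)$, so that $c_i=2\delta_i$ is the Chern class of $\Hom(\ell_i,\E_{p_i}/\ell_i)$. Given a symplectic basis $(e_j)$ of $H^1(C)$, define $\alpha$ and $\psi_j$ by
\begin{equation}\label{eq:c2}
-c_2(\E)=\delta_1^2+\Psi+\big(\tfrac12\textstyle\sum\delta_i-\alpha\big)\pt,\qquad \Psi=\sum\psi_j\otimes e_j .
\end{equation}
Then $\Psi^2=4\gamma\pt$. By \cite{AB} and the projective bundle formula,
$$
H^*(\B;\Q)=S_0\otimes{\textstyle\bigwedge},\qquad S_0=\Q[\alpha,\delta_1,\dots,\delta_m]/(\delta_i^2-\delta_j^2).
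$$
In $S_0$ we write $u=\delta_1^2$. Riemann--Roch gives, for any family of stable bundles,
\begin{equation}\label{eq:h}
h:=c_1(\M)=\int_C(4c_2-c_1^2)(\E)+\sum c_i=4\alpha .
\end{equation}

From now on \emph{degree} means half the cohomological degree. Thus $\alpha$, $\delta_i$, $u$, $\psi_j$, $\gamma$, $\tau_i$ have degrees $1$, $1$, $2$, $\frac32$, $3$, $0$. The ring $S$ is filtered, with associated graded ring $\Lambda\otimes S_0$. Both $S$ and $S_0$ are free over the polynomials in $\alpha$ and $u$, with basis the square-free monomials in the $\delta_i$.

The quantum product on $H^*(\M)\otimes\Lambda$ is
$$
a*b=\sum_d(a*b)_d\prod_i\tau_i^{c_i(d)} .
$$
The term of a curve class $d$ has degree $\deg a+\deg b-h(d)$, and we say that it has \emph{order} $h(d)$. Since $h$ and the $c_i$ span $H^2(\M;\Q)$, this product records all Novikov parameters.

Monodromy of $C$ acts on the $\psi_j$ through $Sp(2g,\Z)$ and fixes $\alpha$ and the $\delta_i$. By deformation invariance and Zariski density, $Sp(2g,\Q)$ preserves the quantum product. As a representation,
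$$
{\textstyle\bigwedge}=\bigoplus_{l=0}^g{\textstyle\bigwedge_0^l}\otimes\Q[\gamma]/(\gamma^{g-l+1}),
$$
and $\psi_{[l]}=\psi_1\cdots\psi_l$ is a highest weight vector of $\bigwedge_0^l$.

\section{Classical relations and dual cycles}\label{se:3}

Put $z_0=y^2-u$. Let $X_0(\eta,k)=y^{(m+k)/2}(1+O(y^{-1}))$ be the solution, over $S_0[\gamma]$, of
\begin{equation}\label{eq:ode0}
\frac{dX_0}{X_0}=\Big(\frac{m+k}2\,y-\alpha-B_\eta-\frac\gamma{y^2}\Big)\frac{dy}{z_0}.
\end{equation}
Let $w^p(\eta,k)$ be the coefficient of $y^{-1}$ in $y^pX_0(\eta,k)/z_0$. It is homogeneous of degree $p-1+(m+k)/2$. From $(y-\eta_i\delta_i)X_0(\eta,k)=X_0(\sigma_i\eta,k+2)$ we obtain
\begin{equation}\label{eq:L0}
w^{p+1}(\eta,k)-\eta_i\delta_i\,w^p(\eta,k)=w^p(\sigma_i\eta,k+2).
\end{equation}

Fix a type $(\eta,k)$ with $k\ge-1$. Let $J$ be the Picard variety in degree $d=(k-\sum\eta_i)/4$, and let $\L$ be a normalized Poincar\'e bundle, with
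$$
c_1(\L)=d\pt+\Xi,\qquad \Xi=\sum\phi_j\otimes e_j .
$$
On $\B\times J$ there is a two-term complex $K$ whose $H^0$ consists of zero and the maps of type $(\eta,k)$. Its class is
$$
R\pi_*(\L^{-1}\otimes\E)-\sum_{\eta_i=1}\L_{p_i}^{-1}\otimes\E_{p_i}/\ell_i,
$$
and $-K$ has rank $e=2g-2+(m+k)/2$. For $x\in H^*(J)$ we define
$$
\rho_{\eta,k}(x)=\int_J x\,c_{e+1}(-K)\in H^*(\B).
$$

\begin{Proposition}\label{prop:rho}
For $\chi\in\bigwedge_0^l$ we have $\rho_{\eta,k}(\chi(\phi))=(-1)^l\,2^{g-l}\,\chi(\psi)\,w^{g-l}(\eta,k)$.
\end{Proposition}

\begin{proof}
The class $c_{e+1}(-K)$ is the coefficient of $y^{-1}$ in $\mathbf e(-K)=\sum_jc_j(-K)y^{e-j}$. Let
$$
\Phi(y,u)=\sum_\pm(y\pm\sqrt u)\big(\log(y\pm\sqrt u)-1\big),\qquad s=\partial_u\Phi=\frac1y+\frac u{3y^3}+\cdots .
$$
Then $\partial_y\Phi=\log z_0$ and $\partial_ys=-1/z_0$. By Grothendieck--Riemann--Roch,
$$
\log\mathbf e\big(R\pi_*(\L^{-1}\otimes\E)\big)=(1-g)\log z_0+\int_C\Phi\big(y-c_1(\L),-c_2(\E)\big).
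$$
We expand to second order, which is exact on a curve. Using \eqref{eq:c2} and $\log(y+\delta_i)=\frac12\log z_0+\delta_is$, we get
\begin{align*}
\log\mathbf e(-K)={}&\Big(g-1+\frac{m+k}4\Big)\log z_0+(\alpha+B_\eta)s+\gamma\Big(\frac1{yz_0}-2\partial_us\Big)\\
&-\frac y{z_0}\int_C\Big(\Xi+\frac{\Psi}{2y}\Big)^2 .
\end{align*}
The coefficient of $\gamma$ has $y$-derivative $-1/(y^2z_0)$. Hence the first line equals $\log\big(z_0^{g-1}X_0(\eta,k)\big)$.

By equivariance we may take $\chi(\phi)=\phi_1\cdots\phi_l$. Recall that $\int_C\Xi^2=-2\theta$, with $\int_J\theta^g=g!$. After the substitution $\phi_j\mapsto\phi_j-\psi_j/2y$, the integral over $J$ of $\chi(\phi)$ times the exponential of the second line is $(-1/2y)^l\,\psi_{[l]}\,(2y/z_0)^g$. The formula follows.
\end{proof}

The unstable locus of $\B$ is stratified by the type $(\eta,k)$, $k\ge1$, of the unique destabilizing subbundle. The stratum $\B_{\eta,k}$ retracts onto the locus $J\times B\C^*$ of split bundles, so its cohomology is $H^*(J)[H]$. We take $H$ to be the Chern class of the character by which $\C^*$ acts on the normal bundle. That bundle has rank $g-1+(m+k)/2$, and its Euler class $\mathrm{Eul}_{\eta,k}$ is a monic polynomial in $H$.

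On the split locus $-c_2(\E)=(c_1(\L)-H/2)^2$. Hence $\delta_i$ restricts to $\eta_iH/2$, the class $\alpha$ restricts to $2\theta+kH/4$, and $\psi_j$ restricts to $-H\phi_j$. In particular $H^*(\B_{\eta,k})$ is generated as an $S_0$-module by the primitive classes $\chi(\phi)$.

\begin{Proposition}\label{prop:class}
Let $k\ge1$. The class $\rho_{\eta,k}(x)$ restricts to $x\cdot\mathrm{Eul}_{\eta,k}$ on $\B_{\eta,k}$. It restricts to zero on $\M$ and on all other strata $\B_{\eta',k'}$ with $k'\le k$.

The map $H^*(\B)\to H^*(\M)$ is onto. Its kernel is generated by the classes $\chi\cdot w^p(\eta,1)$ with $\chi\in\bigwedge_0^l$, $p\ge g-l$ and $\eta$ admissible.
\end{Proposition}

\begin{proof}
Remove the strata with $k'>k$. On what is left, every map of type $(\eta,k)$ is the inclusion of the destabilizing subbundle. So the degeneracy locus of $K$ is the graph of $\B_{\eta,k}\to J$, which is smooth of the expected codimension $e+1$. By the Porteous formula, $\rho_{\eta,k}(x)$ is the Gysin image of $x$ there. This proves the first two assertions.

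The Euler classes are not zero divisors, so the Gysin sequences split into short exact sequences \cite{AB,N}. This gives surjectivity. It also shows, by induction on $k$, that the kernel is generated by the classes $\rho_{\eta,k}(\chi(\phi))$ with $k\ge1$. By \eqref{eq:L0}, the $w^r(\eta,k)$ with $k\ge1$ generate the same ideal as the $w^p(\eta,1)$ with $p\ge r$. Now apply Proposition~\ref{prop:rho}.
\end{proof}

\begin{Corollary}\label{cor:low}
Let $0\le r\le g$ and $l=g-r$, and let $f\in S_0[\gamma]$ be homogeneous.
\begin{enumerate}
\item If $\deg f<n+r$ and $f\psi_{[l]}=0$ in $H^*(\M)$, then $\gamma^{r+1}$ divides $f$.
\item If $f\in S_0$, $\deg f<n$ and $\gamma^rf\psi_{[l]}=0$ in $H^*(\M)$, then $f=0$.
\end{enumerate}
\end{Corollary}

\begin{proof}
(1) Take a multiple of a generator $\chi\cdot w^p(\eta,1)$ with $\chi\in\bigwedge_0^{l'}$, and project it to the highest weight space of type $\bigwedge_0^l$. The result is a sum of multiples of $\gamma^j\psi_{[l]}w^p(\eta,1)$ with $l+2j\ge l'$. The factor $\gamma^jw^p(\eta,1)$ has degree at least $3j+n+g-l'\ge n+r$. Hence $f\psi_{[l]}$ already vanishes in $H^*(\B)$, which means that $\gamma^{r+1}$ divides $f$.

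(2) Multiplying by $\psi_{g+1}\cdots\psi_{g+l}$ gives $f\psi_1\cdots\psi_{2g}=0$. For reasons of weight, $f\psi_{[g]}$ can pair nontrivially only with $S_0\psi_{g+1}\cdots\psi_{2g}$. By Poincar\'e duality $f\psi_{[g]}=0$, and (1) with $r=0$ applies.
\end{proof}

Let $\eta$ be admissible, and let $L$ range over line bundles with parabolic structure of type $(-\eta,-1)$. The parabolic extension groups $\Ext^1(L^{-1},L)$ form a vector bundle $\W_\eta$ of rank $g+n\ge2$ over the Picard variety. Every nonsplit extension is stable, because a destabilizing subbundle would map isomorphically to $L^{-1}$. We thus get a map
$$
j_\eta:\P(\W_\eta)\to\M
$$
from a variety of dimension $\dim\M-(g+n-1)<\dim\M$.

For a stable bundle, every map of type $(-\eta,-1)$ is the inclusion of a subbundle. So $\P(\W_\eta)$ is the space of such maps up to scale, and it has the expected dimension. The Porteous formula gives
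\begin{equation}\label{eq:dual}
j_{\eta*}(x)=\rho_{-\eta,-1}(x)\quad\text{in }H^*(\M),\qquad x\in H^*(J).
\end{equation}
We call a point of $\M$ \emph{general} if it lies outside the images of the $j_\eta$. All line subbundles of a general point have $k\le-3$.

\section{Lines and conics}\label{se:4}

\begin{Lemma}\label{le:curves}
Let $f:\P^1\to\M$ be a nonconstant map, of class $d$.
\begin{enumerate}
\item If $h(d)=1$, then $f$ comes from a line in a fiber of a unique $\P(\W_\eta)$, and this line is unique. Moreover $c_i(d)=\eta_i$ and $H^1(f^*T\M)=0$.
\item If $h(d)=2$ and $f$ meets a general point, then there is an index $i$ with $c_i(d)=\pm2$ and $c_j(d)=0$ for $j\ne i$. For each $i$ and each sign there is exactly one such pointed map through a general point.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\E$ be the family on $\P^1\times C$, and put $\Delta=(4c_2-c_1^2)(\E)$. By \eqref{eq:h}, $h(d)=\Delta+\sum c_i(d)$. Let $\O(a)\oplus\O(b)$, with $a\ge b$, be the splitting type of $\E$ on $\P^1\times\{x\}$ for generic $x\in C$.

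Suppose first that $a>b$. Then there is an exact sequence
$$
0\to\O(a)\boxtimes L\to\E\to I_Z\otimes(\O(b)\boxtimes L^{-1})\to0
$$
with $Z$ finite, and $\Delta=4|Z|-4(a-b)\deg L$. Let $(\eta',k)$ be the type of $L$ at a generic point of $\P^1$. Then
$$
c_i(d)=-\eta_i'\,(a-b+2\nu_i),\qquad \nu_i\ge0 .
$$
Here $\nu_i$ is the number of zeros, on $\P^1\times\{p_i\}$, of $\O(a)\to\ell_i$ if $\eta'_i=1$ and of $\O(a)\to\E_{p_i}/\ell_i$ if $\eta'_i=-1$. Since $\sum_{\eta'_i=1}\nu_i\le|Z|$,
$$
h(d)\ \ge\ -k(a-b)+2|Z|+2\sum_{\eta'_i=-1}\nu_i .
$$
Every bundle in the family receives a map of type $(\eta',k)$. So $k\le-1$. If $f$ meets a general point, then $k\le-3$ and $h(d)\ge3$.

If $h(d)=1$, then $a-b=-k=1$, $Z$ is empty and all $\nu_i$ vanish. Thus $\E$ is the family of extensions parametrized by a line in a fiber of $\P(\W_{-\eta'})$, and this line is determined by $f$. The bundle $f^*T\M$ is $R^1\pi_*$ of the sheaf of traceless parabolic endomorphisms. It is therefore filtered by quotients of sums of copies of $\O(1)$, $\O$ and $\O(-1)$, and it has no $H^1$.

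Suppose now that $a=b$, and twist so that $a=b=0$. Let $\O(\kappa_x)\oplus\O(-\kappa_x)$, $\kappa_x\ge0$, be the splitting type over $x\in C$. The sheaf $R^1\mathrm{pr}_{C*}\E(-1)$ has length $c_2(\E)=\Delta/4$, and its fiber at $x$ has dimension $\kappa_x$. So $c_2(\E)\ge\sum\kappa_x$. Also $c_i(d)=-2\deg\ell_i\ge-2\kappa_{p_i}$. Hence $h(d)$ is even and at least $2c_2(\E)$. This finishes the proof of (1).

If $h(d)=2$, two cases remain.
\begin{itemize}
\item We have $c_2(\E)=0$. Then $\E$ is pulled back from $C$, one line $\ell_i$ runs once through $\P(E_{p_i})$, and the other lines are fixed. Here $c_i(d)=2$.
\item We have $c_2(\E)=1$, with $c_i(d)=-2$ for one $i$ and $c_j(d)=0$ for $j\neq i$.
\end{itemize}
The elementary transformation $\E\mapsto\ker(\E\to\E_{p_i}/\ell_i)$ preserves stability and generality. It replaces $\Delta$ by $\Delta+2c_i(d)$ and $c_i(d)$ by $-c_i(d)$. So it turns the second case into the first one, for bundles of determinant $\O(-p_i)$.

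In the first case the pointed map is determined by the image of the marked point. It exists at every general point, because moving $\ell_i$ changes the value of $k$ of any subbundle by at most $2$.
\end{proof}

A polynomial in the generators restricts on $\B_{\eta,1}$ to a polynomial in $H$ over $H^*(J)$. The same polynomial gives its pullback to $\P(\W_\eta)$, where $H$ is the hyperplane class and $J$ parametrizes the quotients $L^{-1}$. Indeed, the stack of all extensions in $\W_\eta$ retracts onto the same locus of split bundles as $\B_{\eta,1}$. The normal bundle of $\B_{\eta,1}$ is $\W_\eta\otimes\O(1)$, so
$$
H^*(\P(\W_\eta))=H^*(J)[H]/(\mathrm{Eul}_{\eta,1}).
$$

\begin{Proposition}\label{prop:first}
Let $F$ be a polynomial in $\alpha$, the $\delta_i$ and the $\psi_j$. When $F$ is evaluated with the quantum product, its term of order one is
$$
\sum_{\eta\ \mathrm{admissible}}\tau^\eta\,j_{\eta*}\big(\mathrm{quo}_\eta F\big),
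$$
where $\mathrm{quo}_\eta F$ is the quotient in the division of $F|_{\B_{\eta,1}}$ by $\mathrm{Eul}_{\eta,1}$.
\end{Proposition}

\begin{proof}
By Lemma~\ref{le:curves}(1), the space of stable maps with $h(d)=1$ is smooth of the expected dimension. The spaces of fiber lines of the $\P(\W_\eta)$ map to it bijectively. Hence the order one part of $a*b$ is
$$
\sum_\eta\tau^\eta j_{\eta*}\big(j_\eta^*a*_1j_\eta^*b\big),
$$
where $*_1$ is the contribution of fiber lines to the quantum product of $\P(\W_\eta)$.

The fiberwise quantum ring of $\P(\W_\eta)$ is $H^*(J)[H,t]/(\mathrm{Eul}_{\eta,1}-t)$, and the powers $H^i$ with $i<g+n$ receive no correction \cite{AS}. Our generators restrict to polynomials of degree at most $1<g+n$ in $H$. So the coefficient of $t$ in $F$ is $\mathrm{quo}_\eta F$. The projection formula, applied to one factor of a monomial at a time, gives the result.
\end{proof}

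\begin{Proposition}\label{prop:toda}
The class $u=\delta_i*\delta_i-q_i-q_i^{-1}$ does not depend on $i$. Thus $QH^*(\M)$ is an algebra over $S\otimes\bigwedge$.
\end{Proposition}

\begin{proof}
The terms of order zero and one in $\delta_i*\delta_i$ do not depend on $i$, because $\delta_i^2$ restricts to $H^2/4$ on every $\B_{\eta,1}$. By the divisor axiom, the term of order two is
$$
\sum_{h(d)=2}\delta_i(d)^2\,\langle\mathrm{pt}\rangle_d\prod_j\tau_j^{c_j(d)} .
$$
No line meets a general point. So the stable maps of degree two through a general point are those of Lemma~\ref{le:curves}(2), and they have no automorphisms. Through a sufficiently general point they are free, hence unobstructed. Each of the $2m$ classes therefore has $\langle\mathrm{pt}\rangle_d=1$, and the sum is $q_i+q_i^{-1}$.
\end{proof}

\section{A recursion formula}\label{se:5}

Put $\varepsilon_p=(-1)^{g+p}$ and $X^*(\eta,k)=\tau^\eta X(-\eta,-k)$. For every type define
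$$
Y^p(\eta,k)=\langle y^pX(\eta,k)\rangle-\varepsilon_p\langle y^pX^*(\eta,k)\rangle .
$$
Then $W^p_\eta=Y^p(\eta,1)$, and
\begin{equation}\label{eq:sym}
Y^p(\eta,k)=-\varepsilon_p\,\tau^\eta\,Y^p(-\eta,-k).
\end{equation}
We write $V^p_\zeta=Y^p(\zeta,3)$ when $\sum\zeta_i\equiv3\pmod4$. For admissible $\eta$ we denote by $\eta^{(i)}$ the admissible vector $-\sigma_i\eta$.

Give $y$ degree one. Then \eqref{eq:ode} and \eqref{eq:ode0} differ only by terms whose degree is lower by at least two. Consequently
\begin{equation}\label{eq:lead}
\begin{aligned}
W^p_\eta&=w^p(\eta,1)-\varepsilon_p\tau^\eta w^p(-\eta,-1)+(\text{degree}\le n+p-2),\\
V^p_\zeta&=w^p(\zeta,3)+(\text{degree}\le n+p-1),
\end{aligned}
\end{equation}
for any lifts of the $w$'s to polynomials in $\alpha,\delta_i,\gamma$.

\begin{Theorem}\label{thm:rec}
For admissible $\eta$, every $i$ and every integer $p$,
\begin{align}
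V^p_{\sigma_i\eta}={}&W^{p+1}_\eta-\eta_i\delta_iW^p_\eta-\varepsilon_p\tau^\eta W^p_{\eta^{(i)}},\label{eq:L}\\
(n+p+1)W^{p+1}_\eta={}&(\alpha+B_\eta)W^p_\eta+p\,uW^{p-1}_\eta+\gamma W^{p-2}_\eta\label{eq:D}\\
&+\varepsilon_p\tau^\eta\Big(2p\,V^{p-1}_{-\eta}+\sum_iW^p_{\eta^{(i)}}\Big).\notag
\end{align}
\end{Theorem}

\begin{proof}
Let $\partial=(z-z^{-1})\,d/dy$, so that $\partial z=2yz$ and $\langle\partial F\rangle=0$ for every series $F$. We claim that
\begin{equation}\label{eq:lax}
X(\eta,k+4)=zX(\eta,k),\qquad (y-\eta_i\delta_i)X(\eta,k)=(z-q_i^{\eta_i})X(\sigma_i\eta,k-2).
\end{equation}
In both identities the leading coefficients agree, so it is enough to compare logarithmic derivatives. The first identity is then clear. For the second, write $q=q_i^{\eta_i}$ and $\delta=\eta_i\delta_i$. The equality to be checked reduces to
$$
\frac{y+\delta}2\Big(\frac{z+q}{z-q}+\frac{z+q^{-1}}{z-q^{-1}}\Big)=\frac{z-z^{-1}}{y-\delta}.
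$$
This holds because $y^2-\delta^2=(z-q)(z-q^{-1})/z$ in $S$.

Using \eqref{eq:lax}, we rewrite \eqref{eq:ode} as
\begin{equation}\label{eq:der}
\partial X(\eta,k)=\Big(\frac{m+k}2\,y-\alpha-B_\eta-\frac\gamma{y^2}\Big)X(\eta,k)+\sum_iq_i^{\eta_i}X(\sigma_i\eta,k-2).
\end{equation}

The substitution $\iota:(y,z)\mapsto(-y,z^{-1})$ preserves $\partial$ and $\omega$. It turns equation \eqref{eq:ode} for $(\eta,k)$ into the one for $(-\eta,-k)$. Thanks to the factor $\tau^\eta$, the series $X^*$ also satisfy \eqref{eq:lax} with $(y,z)$ replaced by $(-y,z^{-1})$. Hence they satisfy \eqref{eq:der} with the same replacement. Since $\varepsilon_p\,y^p=(-1)^g(-y)^p$, each linear relation among the $\langle y^pX\rangle$ derived from these identities also holds for the $Y^p$.

First, \eqref{eq:lax} gives
\begin{equation}\label{eq:LY}
Y^{p+1}(\eta,k)-\eta_i\delta_iY^p(\eta,k)=Y^p(\sigma_i\eta,k+2)-q_i^{\eta_i}Y^p(\sigma_i\eta,k-2).
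\end{equation}
Next, $\langle\partial(y^pX(\eta,1))\rangle=0$ and $z-z^{-1}=y^2-u-2z^{-1}$ give
\begin{align*}
(n+p+1)W^{p+1}_\eta={}&(\alpha+B_\eta)W^p_\eta+p\,uW^{p-1}_\eta+\gamma W^{p-2}_\eta\\
&+2p\,Y^{p-1}(\eta,-3)-\sum_iq_i^{\eta_i}Y^p(\sigma_i\eta,-1).
\end{align*}
By \eqref{eq:sym},
$$
q_i^{\eta_i}Y^p(\sigma_i\eta,-1)=-\varepsilon_p\tau^\eta W^p_{\eta^{(i)}},\qquad Y^{p-1}(\eta,-3)=\varepsilon_p\tau^\eta V^{p-1}_{-\eta}.
$$
Substituting these, and taking $k=1$ in \eqref{eq:LY}, we obtain both formulas.
\end{proof}

\section{The quantum relations}\label{se:6}

We begin with the algebraic fact behind the rigidity of the relations. Extend scalars to a field $\K\supset\Q$. For $\epsilon\in\{\pm1\}^m$, the \emph{plane} $\epsilon$ is the homomorphism $S_0\to\K[\alpha,t]$ with $\delta_i\mapsto\epsilon_it$. An element of $S_0$ that vanishes on every plane is zero. On a fixed plane, $B_\eta=tx_\eta$ with $x_\eta=\frac12\sum\eta_i\epsilon_i$. As $\eta$ runs over the admissible vectors, $x_\eta$ takes $n+1$ values, spaced by $2$.

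Let $(D_\eta)$ and $(D'_\eta)$ be families in $S_0$, indexed by the admissible $\eta$ and homogeneous of degrees $d$ and $d+1$. We call them \emph{linked} if
\begin{equation}\label{eq:link}
D'_\eta-D'_{\eta'}=\eta_i\delta_iD_\eta+\eta_j\delta_jD_{\eta'}\qquad\text{whenever }\eta'=\sigma_i\sigma_j\eta,\ i\ne j .
\end{equation}
This is the leading part of the relation obtained from \eqref{eq:L} by eliminating $V^p$.

\begin{Lemma}\label{le:link}
Let $D,D'$ be linked, with $d<n$, and fix a plane. Then $D_\eta=P(x_\eta)$ and $D'_\eta=P'(x_\eta)$ on this plane, for unique polynomials $P,P'\in\K[\alpha,t][x]$ of degree at most $n$ in $x$.

If $P=0$, then $P'$ is constant in $x$. If $P$ has leading term $bx^f$, then $f\le d$ and $P'$ has leading term $tb\,x^{f+1}/(f+1)$.
\end{Lemma}

\begin{proof}
Exchanging $i$ and $j$ in \eqref{eq:link} gives
\begin{equation}\label{eq:square}
(\eta_i\delta_i-\eta_j\delta_j)(D_\eta-D_{\eta'})=0 .
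\end{equation}
If $\eta_i\epsilon_i=-\eta_j\epsilon_j$, then \eqref{eq:square} and \eqref{eq:link} show that $D_\eta=D_{\eta'}$ and $D'_\eta=D'_{\eta'}$ on the plane. Such moves connect all $\eta$ with a given value of $x_\eta$. So $P$ and $P'$ exist, by interpolation.

Choose $\eta$ and $d+1$ disjoint pairs $(i,j)$ of indices with $\eta_i\epsilon_i=\eta_j\epsilon_j=1$. Let $\Sigma\in S_0$ be the alternating sum of the $D_{\eta''}$, where $\eta''$ is obtained from $\eta$ by changing the signs in a subset of these pairs. On our plane, $\Sigma$ is a $(d+1)$-st finite difference of $P$, and every such difference on the $n+1$ points arises in this way.

By \eqref{eq:square}, $\Sigma$ is annihilated by $\eta_i\delta_i-\eta_j\delta_j$ for each of the pairs. So it vanishes on every plane obtained from $\epsilon$ by changing a nonempty subset of the $d+1$ signs $\epsilon_i$, where $i$ runs over the first members of the pairs. On the other hand, the restriction of $\Sigma$ to a plane is a polynomial of degree at most $d$ in the signs of that plane. Its alternating sum over these $2^{d+1}$ planes is therefore zero. Hence $\Sigma$ vanishes on our plane too, and $\deg P\le d$.

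Finally, \eqref{eq:link} gives
$$
P'(x)-P'(x-2)=t\big(P(x)+P(x-2)\big)
$$
at $n$ values of $x$. Both sides have degree less than $n$, so this is an identity. The remaining claims follow from it.
\end{proof}

\begin{Proposition}\label{prop:van}
Let $0\le r\le g$ and $l=g-r$. Then $W^p_\eta*\psi_{[l]}=0$ in $QH^*(\M)$ for all $p\ge r$ and all admissible $\eta$.
\end{Proposition}

\begin{proof}
As $QH^*(\M)$ is free over $\Lambda$, we may work over the field of fractions $\K$ of $\Lambda$. Put $N=n+r$. For $F\in S[\gamma]$ let $\ov F=F*\psi_{[l]}$, with all products quantum. This is a highest weight vector, so its homogeneous components have the form $f\psi_{[l]}$ with $f\in S_0[\gamma]$. The largest degree of such a nonzero component, minus $3l/2$, will be called the \emph{height} of $\ov F$.

We argue by induction on $r$. If $r\ge1$, the induction hypothesis says that $\ov{W^p_\eta}*\psi_{l+1}=0$ for $p\ge r-1$. Permuting the handles, the same holds with $\psi_j$ in place of $\psi_{l+1}$, for $l<j\le g$. Therefore
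\begin{equation}\label{eq:gam}
\ov{\gamma W^p_\eta}=0\qquad\text{for }p\ge r-1 .
\end{equation}
For $r=0$ this holds as well, since $\ov\gamma=0$.

\smallskip
{\bf 1.} \emph{We have $\ov{W^r_\eta}=\ov{\gamma^rD^0_\eta}$, with $D^0_\eta\in S$ of degree at most $n-2r-2$.}

By Propositions~\ref{prop:class} and~\ref{prop:first}, the quantum evaluation of $\rho_{\eta,1}(\phi_1\cdots\phi_l)$ has no term of order zero, and its term of order one is $\tau^\eta j_{\eta*}(\phi_1\cdots\phi_l)$. Here the $\phi_j$ belong to the Picard variety of the quotients $L^{-1}$. Passing from $L^{-1}$ to $L$ changes the sign of each $\phi_j$. So by \eqref{eq:dual} this term equals
$$
(-1)^l\tau^\eta\rho_{-\eta,-1}(\phi_1\cdots\phi_l).
$$
Since $(-1)^l=\varepsilon_r$, Proposition~\ref{prop:rho} and \eqref{eq:lead} show that $\ov{W^r_\eta}$ has height at most $N-2$. For $r=0$ this is the claim.

For $r\ge1$, let $f\psi_{[l]}$ be the leading term of $\ov{W^r_\eta}$. The induction hypothesis gives $f\psi_{[l+1]}=0$. As $\deg f<n+r-1$, Corollary~\ref{cor:low}(1) shows that $\gamma^r$ divides $f$. Since $\gamma^{r+1}\psi_{[l]}=0$, we can subtract an element $\ov{\gamma^rD}$ with $D\in S$ so as to lower the height. The difference is still annihilated by $\psi_{l+1}$, so we can repeat the argument until nothing is left.

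\smallskip
{\bf 2.} \emph{Let $F_j$ be the span of the elements $\ov{fW^r_\eta}$ with $f\in S$ and $\deg f\le j$. If $m\ge5$, then $\ov{W^{r+1}_\eta}\in F_2$ and $\ov{W^{r+2}_\eta}\in F_3$.}

By \eqref{eq:L} with $p=r$ and the connectedness of the cube, all the $\ov{W^{r+1}_\eta}$ and $\ov{V^r_\zeta}$ are congruent modulo $F_1$ to one element $\xi$. Write $\varepsilon=\varepsilon_{r+1}$. By \eqref{eq:D} with $p=r+1$ and \eqref{eq:gam},
$$
(N+2)\,\ov{W^{r+2}_\eta}\equiv\big(\alpha+B_\eta+(2N+3)\,\varepsilon\tau^\eta\big)\,\xi\pmod{F_2}.
$$
We insert this into \eqref{eq:L} with $p=r+1$ and $\zeta=\sigma_i\eta$, and obtain
$$
(N+2)\,\ov{V^{r+1}_\zeta}\equiv\Big(\alpha+B_\zeta+(N+1)\big(\zeta_i\delta_i+\varepsilon\tau^{\sigma_i\zeta}\big)\Big)\,\xi\pmod{F_2}.
$$
The left side does not depend on $i$. Hence
\begin{equation}\label{eq:eig}
(\zeta_i\delta_i-\zeta_j\delta_j)\,\xi\equiv-\varepsilon\tau^\zeta\big(q_i^{-\zeta_i}-q_j^{-\zeta_j}\big)\,\xi\pmod{F_2}.
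\end{equation}
If $m\ge5$, take $(i,j)=(1,2)$ and subtract the same congruence for $\sigma_3\sigma_4\zeta$. This gives
$$
\big(q_1^{-\zeta_1}-q_2^{-\zeta_2}\big)\big(1-q_3^{-\zeta_3}q_4^{-\zeta_4}\big)\,\xi\in F_2 .
$$
The scalar is nonzero, so $\xi\in F_2$. Both claims follow.

\smallskip
{\bf 3.} \emph{We have $\ov{W^r_\eta}=0$.}

If $m=3$ this follows from Step 1, since $n-2r-2<0$. Let $m\ge5$.

Suppose first that $r=0$. By \eqref{eq:D} with $p=0$ we have $\ov{W^1_\eta}=\ov{D^1_\eta}$ with $\deg D^1_\eta\le n-1$. By Corollary~\ref{cor:low}(2), the map $D\mapsto\ov D$ is injective on elements of $S$ of degree less than $n$. So $D^0$ and $D^1$ themselves satisfy \eqref{eq:D} and the relations obtained from \eqref{eq:L} by eliminating $V^0$.

Assume that $D^0\ne0$, and let $d\le n-2$ be the largest degree of the $D^0_\eta$. The components of $D^0$ and $D^1$ in degrees $d$ and $d+1$ are linked. On every plane their polynomials satisfy
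$$
(n+1)P^1=(\alpha+tx)P^0 .
$$
On some plane $P^0\ne0$, say of degree $f\le d$. Comparing the coefficients of $x^{f+1}$ by Lemma~\ref{le:link}, we get $n+1=f+1$, a contradiction.

Suppose now that $r\ge1$. By Steps 1 and 2, $\ov{W^{r+j}_\eta}=\ov{\gamma^rD^j_\eta}$ for $j=0,1,2$, with $D^j_\eta\in S$ and $\deg D^j_\eta\le n-2r-1+j<n$. By Corollary~\ref{cor:low}(2) and \eqref{eq:gam}, the $D^j$ satisfy \eqref{eq:L} for $p=r,r+1$ and \eqref{eq:D} for $p=r+1$, once the $V$'s are eliminated and the term with $\gamma$ is dropped.

Assume that the $D^j$ are not all zero. Let $d$ be the least integer with $\deg D^j_\eta\le d+j$ for all $j$ and $\eta$, so that $d+2<n$. Replace $D^j$ by its component of degree $d+j$. Then $(D^0,D^1)$ and $(D^1,D^2)$ are linked, and on every plane
$$
(N+2)P^2=(\alpha+tx)P^1+(r+1)\,t^2P^0 .
$$
If $P^1\ne0$ has degree $f$, then $P^0$ is zero or has degree $f-1$. The coefficients of $x^{f+1}$ then give $N+2=f+1\le n$, which is false. So $P^1=0$. Lemma~\ref{le:link} gives $P^0=0$, and then $P^2=0$. As this holds on every plane, we contradict the choice of $d$.

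\smallskip
{\bf 4.} \emph{We have $\ov{W^{r+1}_\eta}=0$.}

For $r=0$ this follows from \eqref{eq:D} with $p=0$. For $m\ge5$ it follows from Steps 2 and 3.

There remains the case $m=3$, $r\ge1$. Now all $F_j$ vanish, and $\xi=\ov{W^{r+1}_\eta}=\ov{V^r_\zeta}$. The class $\rho_{\zeta,3}(\phi_1\cdots\phi_l)$ vanishes on $\M$ and on every $\B_{\eta,1}$. By Proposition~\ref{prop:first} and \eqref{eq:lead}, $\xi$ has height at most $N-1$.

Suppose that $\xi\ne0$, with leading term $f\psi_{[l]}$. The product $\zeta_i\zeta_j$ takes both signs. So by \eqref{eq:eig} and \eqref{eq:gam}, this leading term is annihilated by every $\delta_i$ and by $\gamma$. By Poincar\'e duality and $Sp$-invariance it pairs nontrivially with $\alpha^j\psi_{g+1}\cdots\psi_{g+l}$ for some $j$.

Modulo the $\delta_i$ and $\gamma$ we have $w^r(\eta,1)\equiv\alpha^N/N!$. So Proposition~\ref{prop:class} forces $j\le N-1$. Counting degrees,
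$$
2N+r-2=\dim\M-3l=\deg f+j\le2N-2,
$$
which is false. Hence $\xi=0$.

\smallskip
{\bf 5.} Let $p\ge r+1$, and suppose that $\ov{W^{p-1}_\eta}=\ov{W^p_\eta}=0$ for all $\eta$. Then \eqref{eq:L} gives $\ov{V^{p-1}_\zeta}=0$ for all $\zeta$. Now \eqref{eq:D} and \eqref{eq:gam} give $\ov{W^{p+1}_\eta}=0$. This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $A$ be the quotient in the statement. By Propositions~\ref{prop:toda} and~\ref{prop:van} and $Sp$-invariance, there is a filtered homomorphism $A\to QH^*(\M)$. By \eqref{eq:lead}, the leading terms of the defining relations of $A$ are the generators in Proposition~\ref{prop:class}. So $\operatorname{gr}A$ is a quotient of $H^*(\M)\otimes\Lambda$. The composition
$$
H^*(\M)\otimes\Lambda\to\operatorname{gr}A\to\operatorname{gr}QH^*(\M)=H^*(\M)\otimes\Lambda
$$
is the identity. Hence $A\to QH^*(\M)$ is an isomorphism.
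\end{proof}

\section{Examples}\label{se:7}

\begin{Example}
The pentagon space $\M_{0,5}$ is a del Pezzo surface of degree four. The $16$ admissible vectors index its lines, and the $10$ monomials $q_i^{\pm1}$ index its pencils of conics. From \eqref{eq:ode},
$$
\log\big(X(\eta,1)/y^3\big)=\frac{\alpha+B_\eta}{y}-\frac{3u+\sum q_i^{\eta_i}}{2y^2}+\cdots ,
$$
and so
$$
2W^0_\eta=(\alpha+B_\eta)^2-u-\sum_iq_i^{\eta_i}-2\tau^\eta(\alpha-B_\eta).
$$
Setting $\tau_i=1$ and $\delta_i=0$ gives $u=-2$ and $2W^0_\eta=(\alpha-3)(\alpha+1)$. We recover the known eigenvalues $12$ and $-4$ of quantum multiplication by $c_1=4\alpha$ on this surface.
\end{Example}

\begin{Example}
The space $\M_{1,3}$ is a Fano threefold. Here $W^0_\eta=\alpha+B_\eta+\tau^\eta$, and this element annihilates $\psi_1$ and $\psi_2$. The four admissible vectors add up to zero, so
$$
c_1(\M)*\psi_j=-\Big(\frac{\tau_1\tau_2}{\tau_3}+\frac{\tau_1\tau_3}{\tau_2}+\frac{\tau_2\tau_3}{\tau_1}+\frac1{\tau_1\tau_2\tau_3}\Big)\psi_j .
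$$
\end{Example}

\section{Polygons on an elliptic curve}\label{se:8}

In this section $g=0$, so $\gamma=0$. The curve $E_u$ is the cubic $(zy)^2=z(z^2+uz+1)$. It is smooth for $u\ne\pm2$, and otherwise it has a node over $z=\mp1$. The form $\omega$ generates its dualizing sheaf, negation is $(y,z)\mapsto(-y,z)$, and $\iota$ exchanges $O$ and $T$. The series of the previous sections are expansions at $O$.

\begin{proof}[Proof of Theorem~\ref{thm:spec}]
By Theorem~\ref{thm:main}, \eqref{eq:sym} and \eqref{eq:LY}, the spectrum is the subscheme of $\operatorname{Spec}S$ on which all $Y^p(\eta,k)$ with $p\ge0$ vanish. Let $P_i$ be the point $(y,z)=(-\delta_i,q_i)$. By hypothesis these are distinct smooth points of $E^\circ=E_u\setminus\{O,T\}$.

Put $X=X(\mathbf1,m)$ and $X^*=X^*(\mathbf1,m)$, where $\mathbf 1=(1,\dots,1)$. By \eqref{eq:lax}, the series $y^pX(\eta,k)$ are the products $\varphi X$ with
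$$
\varphi=y^pz^j\prod_{i\in I}\frac{y-\delta_i}{z-q_i},\qquad p\ge0,\quad j\in\Z,\quad I\subset\{1,\dots,m\}.
$$
The $i$-th factor has a simple pole at $P_i$ and no other pole on $E^\circ$. So these functions span $H^0(E^\circ,\O(\sum P_i))$. The corresponding $Y^p(\eta,k)$ is $\langle\varphi X\rangle-\langle(\iota^*\varphi)X^*\rangle$.

Consider the pair of formal functions given by $X$ at $O$ and by $-\iota^*X^*$ at $T$. The equations of the spectrum say that this pair is orthogonal to $H^0(E^\circ,\O(\sum P_i))\,\omega$ under the sum of the residues at $O$ and $T$. By Serre duality this holds exactly when the pair is the expansion of a regular function $G$ on $E^\circ$ that vanishes at the $P_i$. Such a function satisfies
\begin{equation}\label{eq:G}
\operatorname{div}G=\sum P_i-mO,\qquad G\sim y^m\ \text{at }O,\qquad G(T)=-\tau_1\cdots\tau_m .
\end{equation}

Conversely, suppose that $G$ satisfies \eqref{eq:G}. Then $dG/G$ has the same poles and residues as the right side of \eqref{eq:ode} for $(\eta,k)=(\mathbf1,m)$. So $G$ solves \eqref{eq:ode} for a unique value of $\alpha$, and its expansions at $O$ and $T$ are $X$ and $-\iota^*X^*$.

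A function $G$ with the first two properties in \eqref{eq:G} exists, and is unique, if and only if $\sum P_i=O$. Its norm is $G(y,z)G(-y,z)=\prod(q_i-z)$, so $G(T)=\pm\tau_1\cdots\tau_m$. Changing the sign of all the $P_i$ replaces $G$ by $-G(-y,z)$, which changes the sign of $G(T)$. Thus exactly one of the two tuples $\pm(P_1,\dots,P_m)$ satisfies \eqref{eq:G}. This proves the bijection.

The argument is equally valid over local Artinian $\C$-algebras. Let $\tau$ vary in the open set allowed by the theorem. The total space of the family of spectra is then \'etale over the variety of tuples $(u,P_1,\dots,P_m)$ of smooth points with $\sum P_i=O$. That variety is smooth, since $P_m$ is determined by the other points. The total space is also finite and flat over the parameters, so its generic fiber is reduced.
\end{proof}

The proof also identifies the eigenvalues. At the point defined by \eqref{eq:G}, the class $\delta_i$ takes the value $-y(P_i)$, and $\alpha+\frac12\sum\delta_i$ is the coefficient of $y^{m-1}$ in the expansion of $G$ at $O$.

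\section{Singular instanton homology}\label{se:9}

We keep $g=0$ and set all $\tau_i$ equal. The quadrics in \eqref{eq:S} then become $\delta_i^2=\delta_j^2$. Writing $\delta$ for a square root of $\delta_i^2$, we have
\begin{align*}
w^0(\eta,1)&=\frac1{n!}\prod_{j=1}^{n}\big(\alpha+B_\eta+(n+1-2j)\delta\big),\\
w^0(-\eta,-1)&=\frac1{(n-1)!}\prod_{j=1}^{n-1}\big(\alpha-B_\eta+(n-2j)\delta\big).
\end{align*}

We use the following results of Kronheimer and Mrowka \cite[Sections 3--5]{KM}. We state them in our notation, after the changes $\delta_i\mapsto\pm\delta_i$ and $\tau\mapsto\tau^{\pm1}$ that account for the choice of orientations.
\begin{enumerate}
\item Each of $I^+$ and $I^-$ is a cyclic module over $\Q[\tau^{\pm1}][\alpha,\delta_1,\dots,\delta_m]$. Its annihilator contains the elements $\delta_i^2-\delta_j^2$, and the leading terms of the annihilator form the ideal of relations of $H^*(\M_{0,m})\otimes\Q[\tau^{\pm1}]$.
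\item For every admissible $\eta$ the annihilator contains an element
$$
w^0(\eta,1)\mp\tau^{\sum\eta_i}\,w^0(-\eta,-1)+(\text{degree}\le n-2),
$$
where the two signs correspond to the two summands.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:AF}]
Since $\sum\eta_i$ is odd, the substitution $\tau\mapsto-\tau$ exchanges the two signs in (2). So it is enough to treat the summand $I$ with the upper sign, for $\tau_1=\cdots=\tau_m=\tau$.

By (1), $I$ is a quotient of the specialization of $S$. By (1) and Corollary~\ref{cor:low}, elements of degree less than $n$ inject into it. By (2) and \eqref{eq:lead}, each $W^0_\eta$ equals in $I$ an element $D^0_\eta$ of degree at most $n-2$.

These two facts and Theorem~\ref{thm:rec} are all that is used in the case $r=0$ of Step 3 of Proposition~\ref{prop:van}. In particular, the independence of the $\tau_i$ plays no role there. That argument, run over $\Q(\tau)$, shows that the polynomials $D^0_\eta$ are zero. By the recursion, every $W^p_\eta$ with $p\ge0$ then vanishes in $I$.

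Theorem~\ref{thm:main} now gives a surjection from the specialized quantum ring onto $I$. By (1) it is an isomorphism on associated graded rings, and therefore an isomorphism.
\end{proof}

\end{document}
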